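\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\E}{\mathrm{E}}
\allowdisplaybreaks

\begin{document}

\title{Exact Channel Synthesis with Unlimited Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact synthesis of a channel whose output is the transcript of a conversation between two terminals with inputs $X$ and $Y$. Suppose the transcript carries $I$ bits of information about the inputs. Known exact schemes pay for every round of the conversation. For independent inputs, the best known bound that does not depend on its length is $O(I\log^2 I)$ bits, and it requires allowing errors. We give an exact scheme that uses $O(I+I(X;Y)+1)$ bits on average, for every input distribution and any number of rounds. For independent inputs this is optimal up to constants, and it yields a direct sum theorem with only constant loss. We also show that the leading constant cannot be one.
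\end{abstract}

\section{Introduction}
The most basic fact about compression is that a message can be replaced by about as many bits as the information it carries. Huffman coding does this for a deterministic message. Channel synthesis does it for a noisy one: with common randomness, a sender who observes $X$ can make a receiver produce $Z$ with exactly a prescribed conditional distribution, using $I+O(\log(I+2))$ bits, where $I=I(X;Z)$~\cite{Harsha,LiElGamal}. The excess over $I$ is the \emph{redundancy}. Sriramu and Wagner~\cite{SW} identified its leading term for memoryless channels, and the one-way problem is now understood to within an additive constant~\cite{FHAL}.

We ask whether this fact survives interaction. Two terminals hold inputs $X$ and $Y$ and take turns sending noisy messages, each depending on the earlier ones. They want to produce the transcript $Z$, with exactly the right distribution, at a cost comparable to $I=I(X,Y;Z)$. Compressing conversations was a main application of the one-shot theorem in~\cite{Harsha}, because it leads to \emph{direct sum} theorems, which say that $n$ independent instances of a task cost about $n$ times as much as one. But synthesizing the messages one at a time costs at least one bit per round, and the number of rounds can be arbitrarily large compared with $I$.

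The standard remedy is to cut the conversation wherever a terminal's likelihood ratio has changed by a constant factor, and to synthesize one piece at a time~\cite{BBCR}. The difficulty is that each cut is known to only one terminal, and naming it may take arbitrarily many bits. For independent inputs, Kol~\cite{Kol} and Sherstov~\cite{Sherstov} overcame this at the price of some error and a cost superlinear in $I$.

Our scheme does not name the cut. The terminals hold a sample that is correct up to the cut, and they name only a publicly defined cell that contains it. The terminal that owns the cut then redraws the whole cell by rejection sampling. If the other terminal turns out to have a cut in the same cell, they try again with much finer cells. They keep the old sample whenever the new one cannot be used, so no error is introduced. Such a coincidence is very unlikely for independent inputs. For dependent inputs, its cost is paid for by a decrease in the conditional mutual information between them.

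The resulting scheme is exact and uses $O(I+I(X;Y)+1)$ bits. We also exhibit conversations with independent inputs that need $1.001\,I$ bits, with $I$ arbitrarily large. For independent inputs, the worst-case redundancy is therefore $\Theta(I)$ with interaction, compared with $\Theta(\log I)$ without it.

\section{Background}
Bennett et al.~\cite{Bennett} found the asymptotic cost of one-way synthesis with unlimited common randomness. Cuff~\cite{Cuff} found the tradeoff with limited common randomness for approximate synthesis, and Yu~\cite{Yu} recently did so for exact synthesis. The one-shot bounds of Harsha et al.~\cite{Harsha} and Li and El Gamal~\cite{LiElGamal} have logarithmic redundancy, which Braverman and Garg~\cite{BG} showed to be necessary. Sharper one-way results appear in~\cite{SW,FSW,FHAL,Li}.

For many independent copies of a conversation, Braverman and Rao~\cite{BR} showed that amortized communication equals information, and Yassaee et al.~\cite{YGA} determined the rate region for approximate synthesis. These results spread the cost of each round over the copies.

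The compression of a single conversation has been studied mainly in communication complexity, where Chakrabarti et al.~\cite{CSWY} connected information cost with direct sums. We review the known bounds in Section~\ref{sec:prior}.

\section{Problem Setup}
Alice observes $X$ and Bob observes $Y$, where $(X,Y)\sim p_{XY}$ on finite alphabets. Logarithms are to base $2$ unless written $\ln$. All unspecified constants are absolute.

\begin{definition}
An \emph{interactive channel} is a finite rooted binary tree in which each internal node belongs to Alice or to Bob. Starting from the root, the owner of the current node $u$ chooses a child at random, using a kernel $p_u(\cdot|x)$ if the owner is Alice and $p_u(\cdot|y)$ if it is Bob. The output $Z$ is the leaf that is reached.
\end{definition}

Thus an interactive channel is a private-coin communication protocol and $Z$ is its transcript. An ordinary channel is the case in which Alice owns every node.

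\begin{definition}
In a \emph{code}, the terminals share a random variable $\omega$ that is independent of $(X,Y)$, and they exchange bits. The earlier bits and $\omega$ determine whether the exchange is over and, if not, who speaks next. Each bit is a function of these and of the speaker's input. The output $\hat Z$ is a function of $\omega$ and the final bit string $M$. The code \emph{simulates} the channel if $(X,Y,\hat Z)$ has the same distribution as $(X,Y,Z)$.
\end{definition}

Private coins may be used freely, since they can be included in $\omega$.

\begin{definition}
The \emph{cost} $R$ of an interactive channel is the infimum of the expected length $\E[\ell(M)]$ over all codes that simulate it.
\end{definition}

For each $\omega$ the possible strings $M$ form a prefix-free set. Hence $\E[\ell(M)]\ge H(M|\omega)\ge I(X,Y;M,\omega)$, and
\begin{equation}\label{eq:trivial}
R\ge I(X,Y;Z).
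\end{equation}
We want to know how far $R$ can be from this bound.

\section{Prior Results}\label{sec:prior}
Write $I=I(X,Y;Z)$, and suppose the tree has depth $d$ and $r$ rounds. Applying~\cite{Harsha} to each round gives
\begin{equation}
R\le I+O\big(r\log(2+I/r)\big).
\end{equation}
Linear bounds are known for deterministic protocols~\cite{DW}, and for conversations over a binary symmetric channel in terms of its total capacity~\cite{BM}. For general interactive channels we know of no earlier bound on $R$ in terms of $I$ alone, even for independent inputs.

If a small constant error in total variation is allowed, the following costs are achievable.
\begin{center}
\begin{tabular}{lll}
\hline
 & Inputs & Bits\\ \hline
Barak et al.~\cite{BBCR} & arbitrary & $I\,\mathrm{polylog}(d)$\\
Braverman and Kol~\cite{BK} & arbitrary & $\mathrm{poly}(I)\log\log d$\\
Kol~\cite{Kol} & independent & $I^2\,\mathrm{polylog}(I)$\\
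Sherstov~\cite{Sherstov} & independent & $O(I\log^2 I)$\\ \hline
\end{tabular}
\end{center}
Ganor, Kol and Raz~\cite{GKR} showed that with dependent inputs $2^{\Omega(I)}$ bits can be necessary, even with error. So a linear bound for all inputs must contain some term besides $I$.

\section{Results}

\begin{theorem}[Achievability]\label{thm:ach}
There is an absolute constant $c$ such that, for every input distribution and every interactive channel,
\begin{equation}
R\le c\,\big(I(X,Y;Z)+I(X;Y)+1\big).
\end{equation}
In particular, if $X$ and $Y$ are independent, then $I(X,Y;Z)\le R\le c\,(I(X,Y;Z)+1)$.
\end{theorem}

The bound does not involve the depth, the number of rounds or the alphabet sizes. Since the simulation is exact, it preserves every error probability and distortion of the original conversation. This gives a general direct sum theorem.

A \emph{task} is a nonempty convex set $\mathcal K$ of distributions of $(X,Y,W)$, where $W$ has a fixed finite alphabet and $(X,Y)\sim p_{XY}$. Examples are synthesizing a given channel $p_{W|XY}$, meeting a distortion constraint, and computing a function or relation with error at most $\epsilon\ge0$. Consider codes that take $n$ i.i.d.\ input pairs and output $W^n$, with the distribution of each $(X_i,Y_i,W_i)$ in $\mathcal K$. Let $R_n(\mathcal K)$ be the infimum of $\frac1n\E[\ell(M)]$ over such codes.

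\begin{corollary}[Direct sum]\label{cor:sum}
For every task and every $n$,
\begin{equation}
R_n(\mathcal K)\le R_1(\mathcal K)\le c\,\big(R_n(\mathcal K)+2I(X;Y)+1\big).
\end{equation}
\end{corollary}

For independent inputs, $n$ instances therefore cost at least $n(R_1(\mathcal K)/c-1)$ bits. There is no restriction on rounds and no loss in the error probability. The proof is in the Appendix.

In the one-way problem the ratio of cost to information tends to one. With interaction it need not.

\begin{theorem}[Converse]\label{thm:conv}
There are interactive channels with independent inputs and arbitrarily large $I(X,Y;Z)$ for which
\begin{equation}
R\ge 1.001\,I(X,Y;Z).
\end{equation}
\end{theorem}

We have not tried to optimize either constant, and the best one remains open. We also make no claim of computational efficiency.

\section{Achievability}
The scheme moves down the tree in \emph{epochs}. An epoch starts and ends at nodes known to both terminals. Its expected cost is charged to the information that it reveals and to the dependence between the inputs that it removes.

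Several ingredients are borrowed. Cutting where the likelihood ratio has moved, and the two-sided rejection step that opens an epoch, come from Barak et al.~\cite{BBCR}. The idea of using the known input distributions to replace private cuts with public ones is due to Kol~\cite{Kol} and Sherstov~\cite{Sherstov}. As in Sriramu and Wagner~\cite{SW}, we first fix a coarse statistic of the output and then draw the rest conditionally by ordinary rejection sampling. The new ingredient is the redrawing of a held sample inside successively finer cells.

\subsection{Rejection Sampling and Comparison}

\begin{lemma}\label{lem:rs}
Let $\pi$ be a distribution on a finite set that is known to both terminals. Let Alice know a function $\phi$ with values in $[0,B]$, and let $\kappa=\E_\pi[\phi]>0$. She can convey a sample from $\pi\phi/\kappa$ with at most $2\log(B/\kappa)+1$ bits on average.
\end{lemma}
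\begin{proof}
The common randomness supplies i.i.d.\ samples from $\pi$. Alice keeps a sample $z$ with probability $\phi(z)/B$. The first sample she keeps has the required distribution, and its index $i$ is geometric with mean $B/\kappa$. She sends $i$ with the Elias code of length $2\lfloor\log i\rfloor+1$. The bound follows from Jensen's inequality.
\end{proof}

Every random choice in the scheme uses fresh randomness. The \emph{record} is the list of the messages sent and the samples that both terminals have used. It omits private coins and the samples skipped in Lemma~\ref{lem:rs}. Each entry takes countably many values. Given the inputs and the earlier entries, its distribution depends on at most one of $x$ and $y$. For a record $h$ of positive probability, let $\Phi(h)$ be the mutual information between $X$ and $Y$ given $h$.

The next lemma is a form of an inequality used for interactive independence testing in~\cite{HLPS}.

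\begin{lemma}\label{lem:budget}
Let $\mu$ and $\nu$ be the marginals of $X$ and $Y$ given $h$, and let $H$ be the record at a later stopping time. Let $P_H$ be its distribution given $h$. Let $\tilde P_H$ be its distribution when the same rules are followed from $h$ with inputs drawn from $\mu\times\nu$. Then
\begin{equation}
\Phi(h)-\E[\Phi(H)\,|\,h]\ge D(P_H\|\tilde P_H).
\end{equation}
\end{lemma}
\begin{proof}
The two experiments use the same kernel from the inputs to $H$. The chain rule therefore gives
\[
\Phi(h)=D(P_H\|\tilde P_H)+\E\big[D(P_{XY|H}\|\tilde P_{XY|H})\,\big|\,h\big].
\]
The kernel is a function of $(x,H)$ times a function of $(y,H)$, so $\tilde P_{XY|H}$ is a product distribution. The divergence of $P_{XY|H}$ from any product distribution is at least $\Phi(H)$.
\end{proof}

Thus $\Phi$ is a nonnegative supermartingale that starts at $I(X;Y)$. Its expected decreases over disjoint stretches of the scheme add up to at most $I(X;Y)$.

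In a \emph{comparison}, Alice and Bob hold integers $S_A$ and $S_B$, each determined by the holder's input and the record. They must decide without error whether $S_A\le S_B$.

\begin{lemma}\label{lem:compare}
Comparisons can be implemented so that a scheme making $C$ of them spends at most $16(\E[C]+I(X;Y))$ bits on them on average.
\end{lemma}
\begin{proof}
Replace the two numbers by $2S_A$ and $2S_B+1$. Given the current record, let $m$ be the least integer at which one of their two distribution functions reaches $1/2$. By parity, the other is below $1/2$ at $m$. In one \emph{exchange}, each terminal says whether its number is at most $m$. If the answers differ, the comparison is decided. Otherwise they repeat with the new record. At a record of probability zero they simply send the numbers. An undecided exchange strictly shrinks the conditional support of $(X,Y)$, so the procedure ends, correctly, on every input pair.

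Under the product of the current marginals, an exchange is decisive with probability at least $1/2$. Let $\theta$ be the true probability, and let $\Delta$ be the expected decrease of $\Phi$ in the exchange. If $\theta<1/4$, then Lemma~\ref{lem:budget} and Pinsker's inequality give $\Delta\ge1/8$. So $1\le 8(\theta+\Delta)$ in all cases. Sum this over the records at which an exchange begins, weighted by their probabilities. The expected number of exchanges is then at most $8(\E[C]+I(X;Y))$, and each costs two bits.
\end{proof}

\subsection{Marks and Cells}
Let $q_u$ be the distribution of the child of $u$ given that the channel visits $u$, with the inputs averaged out. We first arrange that
\begin{equation}\label{eq:balanced}
q_u(\cdot)\ge 1/4\quad\text{at every internal node }u.
\end{equation}
Delete the subtrees that have probability zero, and contract the nodes left with one child. Now suppose that some bit takes the value $1$, say, with conditional probability $q<1/4$. Put $k=\lceil\frac12\log(1/q)\rceil$ and $r=q^{1/k}\in[1/4,1/2]$. Instead of $1$, the owner sends $1^k$. Instead of $0$, the owner sends $1^i0$, where $i\in\{0,\dots,k-1\}$ is drawn with probability $r^i(1-r)/(1-q)$. Each new bit equals $1$ with conditional probability $r$. The new transcript determines the old one and is independent of $(X,Y)$ given the old one. So $I(X,Y;Z)$ is unchanged, and we may assume~(\ref{eq:balanced}).

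Consider an epoch that starts at an internal node $o$. All of the following notation refers to the subtree below $o$. A \emph{step} is an edge, and it belongs to the owner of its upper node. For a leaf $z$, let $z_t$ be the node reached after $t$ steps toward $z$, with $z_t=z$ for all larger $t$, including $t=\infty$.

Let $P(u)$ be the probability of visiting $u$ when the channel is run from $o$ on inputs $(x,y)$. Let $Q(u)$ be the same probability under the kernels $q$. We also regard $P$ and $Q$ as distributions on leaves. Then
\begin{equation}
P(u)=Q(u)f(u)g(u),
\end{equation}
where $f(u)$ is the product of the ratios $p/q$ over Alice's steps from $o$ to $u$, and $g(u)$ is the product over Bob's. Alice knows $f$ and Bob knows $g$. By~(\ref{eq:balanced}), each ratio lies in $[0,4]$.

Suppose $P(v)>0$, and let $t_A$ and $t_B$ be stopping times of the path that are no earlier than $v$. Then
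\begin{equation}\label{eq:switch}
Q(z|v)\,\frac{f(z_{t_A})}{f(v)}\,\frac{g(z_{t_B})}{g(v)}
\end{equation}
is a probability distribution on the leaves below $v$. It describes the run in which Alice switches to the kernels $q$ after time $t_A$ and Bob does so after time $t_B$. It agrees with $P(\cdot|v)$ through time $\min(t_A,t_B)$.

\emph{Marks.} Going down a path, Alice \emph{marks} a step if, after that step, the ratio of $f$ to its value just after her previous mark is outside $(1/2,2)$. Initially the reference value is $f(o)=1$. After a mark at which $f$ becomes zero, she makes no more marks. Bob marks steps in the same way using $g$. Each terminal marks only its own steps.

Let $\alpha_i$ and $\beta_i$ be the times of Alice's and Bob's $i$th marks, or $\infty$ if these do not exist. They are stopping times. In comparisons, $\infty$ is represented by an integer larger than the depth. The reference value grows by a factor of less than $8$ at each mark. Hence
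\begin{equation}\label{eq:density}
P(u)\le 4\cdot 8^{a+b}\,Q(u)
\end{equation}
if the path to $u$ carries $a$ marks of Alice and $b$ of Bob.

\emph{Cells.} Let $\mu$ and $\nu$ be the marginals of $X$ and $Y$ given the record at the start of the epoch. For $j\ge1$ put
\[
L_j=2^j,\qquad \delta_j=2^{-17L_j}.
\]
The \emph{$j$-weight} of one of Alice's steps is the $\mu$-probability that it is among her first $L_j$ marks. For Bob's steps we use $\nu$. Let $\Lambda_j(u)$ be the total $j$-weight of the path from $o$ to $u$, so that $\Lambda_j(u)\le 2L_j$.

A node is a \emph{$j$-checkpoint} if it is $o$, or a leaf, or if $\lfloor\Lambda_i/\delta_i\rfloor$ increases on the step into it for some $i\le j$. The $j$-checkpoints divide the steps of each path into \emph{$j$-cells}. Both terminals know the checkpoints, and the $(j+1)$-cells refine the $j$-cells. The number of $j$-cells on a path is at most
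\begin{equation}\label{eq:cells}
1+\sum_{i\le j}2L_i/\delta_i\le 2^{19L_j}.
\end{equation}

Let $\mathcal C_j=\mathcal C_j(x,y)$ be the set of leaves on whose path some $j$-cell contains both one of Alice's first $L_j$ marks and one of Bob's first $L_j$ marks.

\begin{lemma}\label{lem:cells}
We have $\E_{\mu\times\nu}[Q(\mathcal C_j)]\le2^{-16L_j}$. Also, $\mathcal C_j(x,y)$ is empty if $\delta_j\le\min(\mu(x),\nu(y))$.
\end{lemma}
\begin{proof}
Fix a leaf. In each of its $j$-cells, the steps other than the last have total $j$-weight below $\delta_j$. A mark of Alice and a mark of Bob lie on different steps, so one of them is not on the last step of its cell. By independence, a given cell contains such a pair with probability at most $\delta_j$ times the $j$-weight of the cell. The sum over cells is at most $2L_j\delta_j\le2^{-16L_j}$. Now average over the leaf.

Under the condition in the second claim, each of the marks in question has $j$-weight at least $\delta_j$, so it ends its cell.
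\end{proof}

\emph{Signatures.} A node $u$ is \emph{marked} if the step into it is marked. Its \emph{$j$-signature} is
\[
\sigma_j(u)=(\mathsf T,a,b,v).
\]
Here $\mathsf T\in\{\mathsf A,\mathsf B\}$ is the terminal that owns this step, $a$ and $b$ count Alice's and Bob's marks on the path to $u$, and $v$ is the checkpoint that starts the $j$-cell containing this step. Since the cells are nested, $\sigma_{j+1}(u)$ determines $\sigma_j(u)$. No path contains two nodes with the same signature.

\subsection{Achievability Scheme}
The first epoch starts at the root, and each later epoch starts where the previous one ended. When an epoch ends at a leaf, that leaf is the output.

We say that the terminals \emph{hold} a marked node $u$ if both know $(\mathsf T,a,b)$ and both know a leaf $z$ whose path passes through $u$. Terminal $\mathsf T$ can then locate $u$, although the other terminal usually cannot.

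\emph{Opening an epoch.} The terminals draw leaves $z\sim Q$ from the common randomness until both approve one. Alice approves with probability $f(z_{\alpha_1})/8$ and Bob with probability $g(z_{\beta_1})/8$. By~(\ref{eq:switch}), this takes $64$ draws on average. Each then says whether it has a mark on the approved path. If neither does, the epoch ends at $z$. Otherwise they compare $\alpha_1$ with $\beta_1$ and enter stage $1$ holding $U_1=z_{\min(\alpha_1,\beta_1)}$.

\emph{Stage $j$.} Write $L=L_j$. The terminals hold a node $U_j$ whose counts satisfy $a,b\le L/2$. We describe the case $\mathsf T=\mathsf A$. In the other case the roles are exchanged.
\begin{enumerate}
\item Alice sends the number of the $j$-cell that contains the step into $U_j$. Both now know $s=\sigma_j(U_j)=(\mathsf A,a,b,v)$. Call $s$ \emph{clean} if the path to $v$ already carries $b$ marks of Bob. Bob says whether $s$ is clean. If it is not, they go to stage $j+1$ with $U_{j+1}=U_j$.

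\item For a leaf $z$ below $v$, let $\eta$ be the time at which the $j$-cell starting at $v$ ends, and let $\beta=\beta_{b+1}$. Let $\mathcal B_s$ be the set of leaves below $v$ with $\alpha_a\le\eta$. Using Lemma~\ref{lem:rs}, Alice conveys a \emph{candidate} leaf with distribution
\begin{equation}\label{eq:F}
F_s(z)=\frac1{\kappa_s}\,Q(z|v)\,\frac{f(z_{\alpha_L})}{f(v)}\,1\{z\in\mathcal B_s\},
\end{equation}
where $\kappa_s$ is the normalizing constant. The ratio $f(z_{\alpha_L})/f(v)$ is at most $B=2\cdot8^L$.

\item Bob approves the candidate with probability $w(z)/16$, where
\[
w(z)=g(z_{\min(\beta,\eta)})/g(v).
\]
He says whether he approves and whether $\beta\le\eta$. If both answers are no, they return to step 2.

\item The last candidate is \emph{accepted} if Bob approved it and $\alpha_a<\beta$.
\begin{itemize}
\item If it is not accepted, they keep the old leaf and go to stage $j+1$ with $U_{j+1}=U_j$.
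\item If it is accepted and $\min(\alpha_L,\beta)\le\eta$, they go to stage $j+1$ with $U_{j+1}=z_{\min(\alpha_L,\beta)}$.
\item If it is accepted and $\min(\alpha_L,\beta)>\eta$, the epoch ends at the checkpoint $z_\eta$.
\end{itemize}
To find which case holds, and the new values of $(\mathsf T,a,b)$, they compare $\beta$ with $\alpha_a,\dots,\alpha_L$, and Alice says whether $\alpha_L\le\eta$.
\end{enumerate}

The counts never decrease, and after stage $j$ they are at most $L=L_{j+1}/2$, as required. Since $\beta$ is Bob's first mark after $v$, we always have $w<16$, and we have $w>1/4$ when $\beta>\eta$. So each candidate is the last with probability at least $1/64$.

We say that stage $j$ has a \emph{collision} if $s$ is not clean or if the last candidate has $\beta\le\eta$. This event is determined by the record. If a stage without a collision fails to end the epoch, then it raises one of the counts to $L_j$.

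\subsubsection{Validity}
Fix the record at the start of the epoch, and fix inputs with $\mu(x)\nu(y)>0$. Comparisons are always correct, so their implementation does not affect the distribution of the held nodes. For a $j$-signature $s$, let $\mathcal A_s$ be the set of leaves whose path contains a node with signature $s$.

\begin{lemma}\label{lem:accept}
Let $s=(\mathsf A,a,b,v)$ be clean, with $a,b\le L/2$ and $P(\mathcal A_s)>0$. Then
\begin{equation}\label{eq:kappa}
P(\mathcal A_s)\le16\,\kappa_sP(v).
\end{equation}
Given acceptance, the path of the candidate through time $\min(\alpha_L,\beta,\eta)$ has the same distribution as under $P(\cdot|\mathcal A_s)$.
\end{lemma}
\begin{proof}
Because $s$ is clean, $\mathcal A_s=\mathcal B_s\cap\{\alpha_a<\beta\}$. Therefore
\[
\kappa_sF_s(z)\,w(z)\,1\{\alpha_a<\beta\}
=Q(z|v)\,\frac{f(z_{\alpha_L})}{f(v)}\,\frac{g(z_{\min(\beta,\eta)})}{g(v)}\,1\{z\in\mathcal A_s\}.
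\]
The candidates are i.i.d., so the distribution of an accepted one is proportional to the left side. The right side is a distribution of the form~(\ref{eq:switch}), restricted to $\mathcal A_s$. That distribution agrees with $P(\cdot|v)$ through time $\min(\alpha_L,\beta,\eta)$, and membership in $\mathcal A_s$ is decided by then. This proves the second claim. It also shows that the right side sums to $P(\mathcal A_s)/P(v)$. Since $w<16$, this sum is at most $16\kappa_s$.
\end{proof}

The next lemma shows that the held node can be exchanged for a fresh one with the same signature without creating a bias. The event $\{U_j=u\}$ includes the requirement that stage $j$ takes place.

\begin{lemma}\label{lem:valid}
For each $j$ there is a function $\lambda_j$ such that, for every marked node $u$,
\begin{equation}\label{eq:inv}
\Pr(U_j=u)=\lambda_j(\sigma_j(u))\,P(u)\le P(u).
\end{equation}
The epoch ends almost surely, at a node $O$ strictly below $o$, and
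\begin{equation}\label{eq:cons}
\E[P(\cdot|O)]=P(\cdot).
\end{equation}
\end{lemma}
\begin{proof}
We prove the equality in~(\ref{eq:inv}) by induction. By~(\ref{eq:switch}), the opening follows $P$ up to the first mark, or up to the leaf if there is no mark. So we may take $\lambda_1=1\{a+b=1\}$.

Assume the equality for $j$. Stage $j$ then has signature $s$ with probability $\lambda_j(s)P(\mathcal A_s)$. Given $s$, the candidates are independent of $U_j$. Let $\rho(s)$ be the probability of acceptance, with $\rho(s)=0$ if $s$ is not clean or has probability zero.

Let $s=(\mathsf A,a,b,v)$ be clean. A node $u$ is of the form $z_{\min(\alpha_L,\beta)}$, for some $z\in\mathcal A_s$ with $\min(\alpha_L,\beta)\le\eta$, exactly when
\[
\sigma_j(u)=(\mathsf A,L,b,v)\qquad\text{or}\qquad
\sigma_j(u)=(\mathsf B,a',b+1,v)\ \text{ with }\ a\le a'<L.
\]
Write $s\to\sigma_j(u)$ in this case, and define the relation symmetrically when $\mathsf T=\mathsf B$. By Lemma~\ref{lem:accept}, given $s$ and acceptance, each such $u$ becomes $U_{j+1}$ with probability $P(u)/P(\mathcal A_s)$. With $s'=\sigma_j(u)$, we obtain
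\[
\Pr(U_{j+1}=u)=P(u)\Big[\lambda_j(s')\big(1-\rho(s')\big)+\sum_{s:\,s\to s'}\lambda_j(s)\rho(s)\Big].
\]
The bracket is a function of $\sigma_j(u)$, and hence of $\sigma_{j+1}(u)$. This completes the induction.

Now let $V_j=U_j$ if stage $j$ takes place, and let $V_j=O$ if the epoch has ended earlier. The opening gives $\E[P(\cdot|V_1)]=P$. We have $V_{j+1}=V_j$ unless stage $j$ accepts. Condition on acceptance with signature $s$. Then $P(\cdot|V_j)$ has mean $P(\cdot|\mathcal A_s)$ by the equality just proved, and $P(\cdot|V_{j+1})$ has the same mean by Lemma~\ref{lem:accept}. Hence $\E[P(\cdot|V_j)]=P$ for all $j$. Evaluating this identity on the set of leaves below $u$ gives the inequality in~(\ref{eq:inv}).

For large $j$, the set $\mathcal C_j$ is empty by Lemma~\ref{lem:cells}, and $L_j$ exceeds the depth. Such a stage has no collision and cannot raise a count to $L_j$, so it ends the epoch. Thus $V_j=O$ for all large $j$, which gives~(\ref{eq:cons}). Finally, either $O$ is a leaf or its path carries a mark, so $O\neq o$.
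\end{proof}

The number of epochs is at most the depth of the tree. Applying~(\ref{eq:cons}) to each epoch in turn shows that, given $(X,Y)$, the final leaf has the distribution of $Z$. So the scheme simulates the channel exactly.

\subsubsection{Rate Analysis}
Let $N$ be the total number of marks on the path from $o$ to $O$. Let $K$ be the largest $L_j$ for which stage $j$ has a collision, with $K=0$ if there is none. We bound the cost of an epoch in terms of $N$ and $K$, and then bound each of these. Lemmas~\ref{lem:cost} and~\ref{lem:marks} hold for fixed inputs.

By~(\ref{eq:kappa}) and~(\ref{eq:inv}), every clean signature $s$ with checkpoint $v$ satisfies
\begin{equation}\label{eq:sigprob}
\Pr(\sigma_j(U_j)=s)\le16\,\kappa_sP(v).
\end{equation}
Sums over $s$ below are over the clean signatures that occur at stage $j$ with positive probability.

\begin{lemma}\label{lem:cost}
In one epoch, the expected number of comparisons and the expected number of other bits are both $O(1+\E[N]+\E[K])$.
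\end{lemma}
\begin{proof}
The opening uses $O(1)$ bits on average and at most one comparison. Stage $j$ uses at most $L=L_j$ comparisons. By~(\ref{eq:cells}), naming the cell takes $O(L)$ bits. Given a clean $s$, there are at most $64$ candidates on average. By Lemma~\ref{lem:rs} and Wald's identity, they cost at most $64\,(2\log(2\cdot8^L/\kappa_s)+3)$ bits on average, including Bob's replies.

A clean signature is determined by $v$, the terminal $\mathsf T$ and that terminal's count. So each $v$ occurs in at most $L$ of them. By~(\ref{eq:sigprob}) and~(\ref{eq:cells}),
\[
\sum_s\frac{\Pr(\sigma_j(U_j)=s)}{\kappa_s}\le16L\sum_vP(v)\le16L\,2^{19L}\le2^{22L},
\]
where $v$ ranges over the $j$-checkpoints that are not leaves. Since $\log t\le t$, we have $\log(1/\kappa_s)\le23L+2^{-23L}/\kappa_s$. The expected cost of stage $j$ is therefore
\[
O\big(L_j\Pr(\text{stage }j\text{ takes place})+2^{-L_j}\big).
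\]
Let $J$ be the last stage, so that $\sum_{j\le J}L_j\le2L_J$. If $J\ge2$, then stage $J-1$ either had a collision or raised a count to $L_{J-1}$. Counts never decrease, so $L_J=2L_{J-1}\le2\max(K,N)$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:marks}
$\E[N]\le4\E[\log(f(O)g(O))]$.
\end{lemma}
\begin{proof}
By~(\ref{eq:cons}), the numbers $\Pr(O=u)/P(u)$ sum to one along every path of positive probability. Run the channel from $o$, and stop at the first time $\tau$ at which their running sum reaches an independent uniform variable on $(0,1)$. Then $\tau$ is a randomized stopping time, and $z_\tau$ has the distribution of $O$.

Under $P$, the process $1/f(z_t)$ is a supermartingale. With $\alpha_0=0$, it follows that
\[
r_i=f(z_{\min(\alpha_{i-1},\tau)})\big/f(z_{\min(\alpha_i,\tau)})
\]
has mean at most one. The function $r-1-\ln r$ is nonnegative, and it is at least $\ln2-\frac12$ outside $(1/2,2)$. Therefore
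\[
\E[\ln f(z_\tau)]=\sum_i\E[-\ln r_i]\ge\sum_i\E[r_i-1-\ln r_i]\ge\big(\ln2-\tfrac12\big)\sum_i\Pr(\alpha_i\le\tau).
\]
Add the corresponding bound for $g$, and use $\ln2/(\ln2-\frac12)<4$.
\end{proof}

\begin{lemma}\label{lem:collide}
Let $h$ and $H$ be the records at the start and the end of an epoch. Under the true distribution of the inputs,
\begin{equation}
\E[K\,|\,h]\le1+\Phi(h)-\E[\Phi(H)\,|\,h].
\end{equation}
\end{lemma}
\begin{proof}
First fix inputs with $\mu(x)\nu(y)>0$, and write $L=L_j$. We bound the probabilities of the two kinds of collision at stage $j$.

If the signature of $U_j$ is not clean, then every leaf below $U_j$ is in $\mathcal C_j$. A path contains at most $L$ marked nodes with both counts at most $L/2$. By~(\ref{eq:inv}) and~(\ref{eq:density}), this kind of collision has probability at most $4L\,8^LQ(\mathcal C_j)$.

Now let $s$ be clean. A candidate with $\beta\le\eta$ lies in $\mathcal C_j\cap\mathcal B_s$. There are at most $64$ candidates on average, so by~(\ref{eq:F}) the conditional probability of a collision is at most
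\[
64\,F_s(\mathcal C_j)\le\frac{128\cdot8^L\,Q(\mathcal C_j\cap\mathcal B_s)}{\kappa_s\,Q(v)}.
\]
By~(\ref{eq:sigprob}) and~(\ref{eq:density}), the signature $s$ has probability at most $64\cdot8^L\kappa_sQ(v)$. The product of these bounds is $2^{13}\,64^LQ(\mathcal C_j\cap\mathcal B_s)$. A leaf belongs to $\mathcal B_s$ for at most $L$ of these signatures, because the leaf, the terminal $\mathsf T$ and that terminal's count determine $v$. Combining the two cases gives
\[
\Pr(\text{stage }j\text{ has a collision})\le2^{14}L\,64^LQ(\mathcal C_j)\le2^{14L}Q(\mathcal C_j).
\]

Next draw the inputs from $\mu\times\nu$. By Lemma~\ref{lem:cells}, stage $j$ then has a collision with probability at most $2^{-2L_j}$. Hence
\[
\E_{\tilde P_H}[2^K]\le1+\sum_{j\ge1}2^{-L_j}\le2.
\]
Since $K$ is a function of $H$, the Donsker--Varadhan inequality gives
\[
\E[K\,|\,h]\le D(P_H\|\tilde P_H)+\log\E_{\tilde P_H}[2^K]\le D(P_H\|\tilde P_H)+1.
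\]
Lemma~\ref{lem:budget} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ach}]
We have shown that the scheme is exact. Let $N_{\rm tot}$ and $K_{\rm tot}$ be the sums of $N$ and $K$ over the epochs, and let $T$ be the number of epochs. The product of the factors $f(O)g(O)$ over the epochs is $p_{Z|XY}(\hat Z|X,Y)/p_Z(\hat Z)$. So Lemma~\ref{lem:marks} and exactness give
\[
\E[N_{\rm tot}]\le4I(X,Y;Z).
\]
Every epoch except possibly the last has $N\ge1$, so $T\le1+N_{\rm tot}$. Summing Lemma~\ref{lem:collide} over the epochs gives
\[
\E[K_{\rm tot}]\le\E[T]+I(X;Y).
\]
By Lemma~\ref{lem:cost}, the expected number of comparisons and the expected number of other bits are both $O(I(X,Y;Z)+I(X;Y)+1)$. By Lemma~\ref{lem:compare}, the same bound holds for the bits spent on comparisons.
\end{proof}

\section{Converse for Independent Inputs}
We use pointer chasing with biased bits. A code that follows the pointers in order spends a whole bit on each of them. A code that runs ahead reveals pointers that turn out not to be needed. Kol and Raz~\cite{KR} used a similar tension to bound interactive channel capacity.

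\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Take a complete binary tree of depth $k$. Each internal node $u$ has an independent bit $\xi_u$ with $\Pr(\xi_u=1)=1/4$, which points to one of its children. The bits at even depths form $X$, and those at odd depths form $Y$. The channel follows the pointers from the root through nodes $Z_0,Z_1,\dots,Z_k=Z$. Thus $I(X,Y;Z)=kh_0$, where $h_0=0.8112\ldots$ is the binary entropy of $1/4$.

Since $Z$ is a function of the inputs, an exact code computes it correctly for almost every $\omega$. It therefore suffices to consider a deterministic code. Let $M_t$ denote its first $t$ bits. Given $M_t$, the inputs are still independent, and a bit sent by one terminal does not change the conditional distribution of the other's input.

Let $\mathcal X_u$ be the event that all of Alice's bits at strict ancestors of $u$ point toward $u$. Define $\mathcal Y_u$ in the same way for Bob, and put
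\[
a_u(t)=\Pr(\mathcal X_u|M_t),\qquad b_u(t)=\Pr(\mathcal Y_u|M_t).
\]
Call one of Bob's nodes $u$ \emph{premature} if, at some time $t$, we have $a_u(t)\le0.9$ and $b_{u'}(t)>0.9$ for a child $u'$ of $u$. Define this symmetrically for Alice's nodes. Let $S$ be the number of premature nodes in the tree.

We first show that
\begin{equation}\label{eq:rounds}
\ell(M)\ge k-2S.
\end{equation}
Let $t_i$ be the first time at which $a_{Z_i}$ and $b_{Z_i}$ both exceed $0.9$. Then $1\le t_1\le\dots\le t_k\le\ell(M)$. Suppose that $Z_{i-1}$ is Bob's node but Alice sends bit $t_i$. At time $t_i-1$ we then have $b_{Z_i}>0.9$, and therefore $a_{Z_{i-1}}=a_{Z_i}\le0.9$. So $Z_{i-1}$ is premature. The same holds with the roles exchanged. Consequently, if neither $Z_{i-1}$ nor $Z_i$ is premature, then bits $t_i$ and $t_{i+1}$ have different senders, and $t_i<t_{i+1}$. This proves~(\ref{eq:rounds}).

We next show that
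\begin{equation}\label{eq:waste}
\E[\ell(M)]\ge kh_0+0.009\E[S].
\end{equation}
Let $G_u$ be the pair of indicators of $\mathcal X_u$ and $\mathcal Y_u$. It is a function of the bits above $u$. Apply the chain rule with the nodes in order of depth. Since the bits are independent,
\[
\E[\ell(M)]\ge I(X,Y;M)\ge\sum_uI(\xi_u;M,G_u)=\sum_uI(\xi_u;M|G_u).
\]
Split each term according to the value of $G_u$. On $\mathcal X_u\cap\mathcal Y_u$, the node $u$ is on the path and $M$ determines $\xi_u$. These parts add up to $kh_0$.

For one of Bob's nodes, consider also the event $\mathcal E_u=\mathcal Y_u\setminus\mathcal X_u$. Let $\tau$ be the first time at which $u$ meets the condition for being premature, or $\ell(M)$ if it never does. The part of $I(\xi_u;M|G_u)$ that comes from $\mathcal E_u$ is at least
\[
\Pr(\mathcal E_u)\,I(\xi_u;M_\tau|\mathcal E_u)
=\E\Big[\Pr(\mathcal E_u|M_\tau)\;d_2\big(\Pr(\xi_u=1|M_\tau,\mathcal E_u)\,\big\|\,\tfrac14\big)\Big],
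\]
where $d_2$ is the binary divergence. If $u$ is premature, then $\Pr(\mathcal E_u|M_\tau)=(1-a_u)b_u\ge0.09$. Also, given $M_\tau$ and $\mathcal E_u$, the bit $\xi_u$ points to $u'$ with probability $b_{u'}/b_u>0.9$. The divergence is then at least $d_2(0.1\|0.25)>0.1$. So this part is at least $0.009\Pr(u\text{ is premature})$. Alice's nodes are treated in the same way, and~(\ref{eq:waste}) follows.

If $\E[S]\ge0.093k$, then~(\ref{eq:waste}) gives $\E[\ell(M)]\ge k(h_0+0.00083)$. Otherwise~(\ref{eq:rounds}) gives $\E[\ell(M)]\ge0.814k$. Both bounds exceed $1.001\,kh_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Harsha} P. Harsha, R. Jain, D. McAllester, and J. Radhakrishnan, ``The communication complexity of correlation,'' \emph{IEEE Trans. Inf. Theory}, vol. 56, no. 1, 2010.
\bibitem{LiElGamal} C. T. Li and A. El Gamal, ``Strong functional representation lemma and applications to coding theorems,'' \emph{IEEE Trans. Inf. Theory}, vol. 64, no. 11, 2018.
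\bibitem{SW} S. M. Sriramu and A. B. Wagner, ``Optimal redundancy in exact channel synthesis,'' in \emph{Proc. IEEE ISIT}, 2024.
\bibitem{FHAL} G. Flamich, S. Hill, F. Alajaji, and T. Linder, ``Functional information, optimal channel simulation and lossy source coding,'' arXiv:2611.20279, 2026.
\bibitem{BBCR} B. Barak, M. Braverman, X. Chen, and A. Rao, ``How to compress interactive communication,'' \emph{SIAM J. Comput.}, vol. 42, no. 3, 2013.
\bibitem{Kol} G. Kol, ``Interactive compression for product distributions,'' in \emph{Proc. ACM STOC}, 2016.
\bibitem{Sherstov} A. A. Sherstov, ``Compressing interactive communication under product distributions,'' \emph{SIAM J. Comput.}, vol. 47, no. 2, 2018.
\bibitem{Bennett} C. H. Bennett, P. W. Shor, J. A. Smolin, and A. V. Thapliyal, ``Entanglement-assisted capacity of a quantum channel and the reverse Shannon theorem,'' \emph{IEEE Trans. Inf. Theory}, vol. 48, no. 10, 2002.
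\bibitem{Cuff} P. Cuff, ``Distributed channel synthesis,'' \emph{IEEE Trans. Inf. Theory}, vol. 59, no. 11, 2013.
\bibitem{Yu} L. Yu, ``Exact common information and exact channel synthesis for correlated discrete sources,'' arXiv:2609.24120, 2026.
\bibitem{BG} M. Braverman and A. Garg, ``Public vs private coin in bounded-round information,'' in \emph{Proc. ICALP}, 2014.
\bibitem{FSW} G. Flamich, S. M. Sriramu, and A. B. Wagner, ``The redundancy of non-singular channel simulation,'' arXiv:2501.14053, 2025.
\bibitem{Li} C. T. Li, ``The optimal constant for one-shot channel simulation and strong functional representation lemma,'' arXiv:2611.13397, 2026.
\bibitem{BR} M. Braverman and A. Rao, ``Information equals amortized communication,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, no. 10, 2014.
\bibitem{YGA} M. H. Yassaee, A. Gohari, and M. R. Aref, ``Channel simulation via interactive communications,'' \emph{IEEE Trans. Inf. Theory}, vol. 61, no. 6, 2015.
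\bibitem{CSWY} A. Chakrabarti, Y. Shi, A. Wirth, and A. Yao, ``Informational complexity and the direct sum problem for simultaneous message complexity,'' in \emph{Proc. IEEE FOCS}, 2001.
\bibitem{DW} M. Dietzfelbinger and H. Wunderlich, ``A characterization of average case communication complexity,'' \emph{Inf. Process. Lett.}, vol. 101, no. 6, 2007.
\bibitem{BM} M. Braverman and J. Mao, ``Simulating noisy channel interaction,'' in \emph{Proc. ITCS}, 2015.
\bibitem{BK} M. Braverman and G. Kol, ``Interactive compression to external information,'' in \emph{Proc. ACM STOC}, 2018.
\bibitem{GKR} A. Ganor, G. Kol, and R. Raz, ``Exponential separation of communication and external information,'' in \emph{Proc. ACM STOC}, 2016.
\bibitem{HLPS} U. Hadar, J. Liu, Y. Polyanskiy, and O. Shayevitz, ``Communication complexity of estimating correlations,'' in \emph{Proc. ACM STOC}, 2019.
\bibitem{KR} G. Kol and R. Raz, ``Interactive channel capacity,'' in \emph{Proc. ACM STOC}, 2013.
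\end{thebibliography}

\appendix
We derive Corollary~\ref{cor:sum} using the embedding argument of~\cite{BBCR,BR}. We need the identity
\begin{equation}\label{eq:intext}
I(X,Y;M)=I(X;M|Y)+I(Y;M|X)+I(X;Y)-I(X;Y|M),
\end{equation}
which follows from the chain rule.

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
Running a one-instance code $n$ times gives $R_n(\mathcal K)\le R_1(\mathcal K)$.

For the other bound, take a code for $n$ instances, with common randomness $\omega$ and bit string $M$. Given a single input pair, the terminals draw a uniform $i\in\{1,\dots,n\}$ from the common randomness and treat their inputs as $(X_i,Y_i)$. They also draw $G_i=(\omega,X^{i-1},Y_{i+1}^n)$ from the common randomness. Alice privately draws $X_{i+1}^n$ given $Y_{i+1}^n$, and Bob privately draws $Y^{i-1}$ given $X^{i-1}$. They run the code and output $W_i$. By convexity, this performs the task.

For each $i$ and almost every value of $G_i$, this procedure is an interactive channel with output $M$. Its tree is finite, because for fixed $\omega$ there are only finitely many inputs. Simulate it using Theorem~\ref{thm:ach}. Since $G_i$ is independent of $(X_i,Y_i)$, identity~(\ref{eq:intext}) gives
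\[
R_1(\mathcal K)\le c\,\Big(\frac1n\sum_{i=1}^n\big[I(X_i;M|Y_i,G_i)+I(Y_i;M|X_i,G_i)\big]+2I(X;Y)+1\Big).
\]
Given $(Y_i,G_i)$, the variables $X_i$ and $Y^{i-1}$ are independent. Hence
\[
I(X_i;M|Y_i,G_i)\le I(X_i;M|X^{i-1},Y^n,\omega).
\]
In the same way, $I(Y_i;M|X_i,G_i)\le I(Y_i;M|Y_{i+1}^n,X^n,\omega)$. The sum over $i$ is therefore at most
\[
I(X^n;M|Y^n,\omega)+I(Y^n;M|X^n,\omega)\le I(X^n,Y^n;M|\omega)\le\E[\ell(M)].
\]
The first inequality here follows from~(\ref{eq:intext}) and from $I(X^n;Y^n|M,\omega)\le I(X^n;Y^n)$, which is a case of Lemma~\ref{lem:budget}. Taking the infimum over codes completes the proof.
\end{proof}

\end{document}
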